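\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}[1]{\C\mathrm{P}^{#1}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Aut}{\mathit{Aut}}
\newcommand{\Diff}{\mathit{Diff}}
\newcommand{\ind}{\mathrm{ind}\,}
\renewcommand{\subsection}{\par\medskip\noindent\refstepcounter{subsection}%
{\bf(\arabic{section}\alph{subsection})} }

\begin{document}
\title{Four-dimensional Dehn twists and a constant polygon}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

Let $(M,\omega)$ be a closed symplectic four-manifold, and $\Aut(M)$ its group of symplectic automorphisms with the $C^\infty$-topology. A Lagrangian sphere $C\subset M$ gives rise to a Dehn twist $\tau_C$, whose square is smoothly isotopic to the identity. Seidel discovered that the isotopy can rarely be made symplectic. We give a short proof of his main theorem \cite[Theorem 0.5]{lectures}, with ``not injective'' strengthened to ``has infinite kernel''.

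\begin{theorem}\label{th:main}
Let $M\subset\CP{n+2}$ be a smooth complete intersection surface with the Fubini-Study form, other than $\CP{2}$ and $\CP{1}\times\CP{1}$. Then
\[
 \pi_0(\Aut(M))\longrightarrow\pi_0(\Diff(M))
\]
has infinite kernel.
\end{theorem}

Following \cite{lectures}, call $\phi\in\Aut(M)$ \emph{potentially fragile} if $(\omega,\phi)$ extends to a smooth family $(\omega^s,\phi^s)$, $0\leq s\ll 1$, of symplectic forms and automorphisms, where $\phi^s$ lies in the identity component of $\Aut(M,\omega^s)$ for $s>0$. Call it \emph{fragile} if moreover $[\phi]\neq 1$ in $\pi_0(\Aut(M))$. We also recover \cite[Corollary 0.6]{lectures}:

\begin{cor}\label{th:fragile}
Each surface in Theorem \ref{th:main} has a fragile automorphism.
\end{cor}

A \emph{$D_4$-configuration} consists of Lagrangian spheres $C,L_1,L_2,L_3$ such that the $L_i$ are pairwise disjoint, and each of them meets $C$ transversally in a single point. All the surfaces above contain one, so the main point is the following statement, which needs no other hypothesis on $M$.

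\begin{theorem}\label{th:d4}
For any $D_4$-configuration in a closed symplectic four-manifold $M$, the class $[\tau_C]\in\pi_0(\Aut(M))$ has infinite order.
\end{theorem}

Here is the argument for $\tau_C^2$. For suitable representatives $\tau_1,\tau_2$ of $[\tau_C]$, the four spheres
\[
 C,\qquad L_1,\qquad \tau_1(L_2),\qquad \tau_1\tau_2(L_3)
\]
pass through one point, and cyclic neighbours in this list meet nowhere else. The constant map to that point is a regular holomorphic rectangle, with one side on each sphere. If $\tau_C^2$ were symplectically trivial, a Hamiltonian isotopy would separate the opposite sides $L_1$ and $\tau_1\tau_2(L_3)$. Insert that isotopy into the Cauchy-Riemann equation and stretch the rectangle. Eventually there are no solutions, so we get a compact one-manifold with a single boundary point, which is absurd.

The proof in \cite{lectures} constructs Floer homology for automorphisms as a module over quantum homology, and an exact sequence for $\tau_C$ from a Lefschetz fibration. It then treats minimal surfaces by a vanishing theorem for Gromov-Witten invariants, and del Pezzo surfaces by computing quantum products. None of this is needed here. We use transversality and compactness for pseudo-holomorphic curves, together with Lazzarini's decomposition of discs. There is no gluing theorem, no orientation of moduli spaces, and no distinction according to the sign of $c_1$. On the other hand, \cite[Corollary 2.9]{lectures} applies to an arbitrary Lagrangian sphere in a wide class of minimal manifolds, and we do not reprove that separate result.

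Among later approaches, Tonkonog \cite{tonkonog} showed that $\tau_C$ has infinite order for surfaces of degree $\geq 3$ in $\CP{3}$, and for further divisors with suitable involutions, by comparing traces on Floer homology. Family Seiberg-Witten invariants give a proof for quartics (Smirnov \cite{smirnov}) and for all symplectic $K3$ surfaces (Mu\~noz-Ech\'aniz \cite{munoz}). For positive rational surfaces, Li, Li and Wu \cite{llw} found that the symplectic Torelli group is trivial when the Lagrangian root system has type $A$, and is a sphere braid group in type $D$. We have not found Theorem \ref{th:d4} in the literature.

Our closest precedent is \cite{knotted}, where $\tau_C^{2r}(L_1)$ is shown to be non-displaceable from a disjoint sphere by a graded Floer homology computation, assuming $[\omega]=0$ and $c_1=0$. The stretching argument is Gromov's \cite{gromov}, in the form used by Oh \cite{oh-energy}. Small triangles between a sphere and twisted Lagrangians appear in \cite{les}, and index restrictions on discs bounded by orientable surfaces are exploited in \cite{charette}. What we add is the use of a third sphere $L_3$ to produce a constant polygon from which the stretching can start.

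\section{Twists and cotangent fibres}

\subsection
We recall the construction from \cite{arnold,knotted}. Write
\[
 T^*S^2=\{(u,v)\in\R^3\times\R^3 : \langle u,v\rangle=0,\ |v|=1\},\qquad \omega=du\wedge dv,
\]
and define Hamiltonian vector fields by $\omega(\cdot,X_H)=dH$. Away from the zero section, $|u|$ generates the unit speed geodesic flow $\sigma$. Choose a smooth function $\theta:[0,\infty)\to[0,\pi]$ with $\theta(r)=\pi-r$ near $0$, $\theta(r)<\pi$ for $r>0$, and $\theta(r)=0$ for $r\geq\epsilon$. The model twist is
\[
 \tau(u,v)=\sigma_{\theta(|u|)}(u,v).
\]
Near the zero section, this is the time $-1$ map of $|u|^2/2$ followed by $(u,v)\mapsto(-u,-v)$, so it extends to a symplectic automorphism of $T^*S^2$. For small $\epsilon$ we can transplant it to $M$, using a diffeomorphism $C\cong S^2$ and a Weinstein neighbourhood. The result $\tau_C$ preserves $C$. It is a standard fact that its symplectic isotopy class does not depend on the choices.

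The next result and the idea of its proof are Seidel's \cite[Section 1]{lectures}. We include the proof for completeness.

\begin{prop}\label{th:potential}
$\tau_C^2$ is potentially fragile. In particular, it is smoothly isotopic to the identity.
\end{prop}

\begin{proof}
Let $\beta$ be the pullback to $T^*S^2$ of the area form of $S^2$. The rotation action of $SO(3)$ is Hamiltonian for $\omega+s\beta$, with moment map
\[
 \mu_s(u,v)=v\times u-sv,\qquad |\mu_s|^2=|u|^2+s^2.
\]
Hence the flow of a function $h(|\mu_s|)$ rotates each point $x$ about the axis $\mu_s(x)$, with angular speed $h'(|\mu_s(x)|)$. For $m\in\R^3$, let $\Phi(m)\in SO(3)$ be the rotation about $m$ through the angle $2\theta(|m|)$. Near $m=0$ this is $\exp(-2m)$, so $\Phi$ is smooth. Thus
\[
 \phi^s(x)=\Phi(\mu_s(x))\,x
\]
is a smooth family of maps supported in $\{|u|\leq\epsilon\}$, with $\phi^0=\tau^2$. For $s\neq 0$ the moment map has no zeros, and $\phi^s$ is the time one map of the smooth compactly supported Hamiltonian $h(|\mu_s|)$, where $h'=2\theta$.

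Since $C\cdot C=-2$, the real homology class of $C$ is nonzero. So there is a closed two-form $\tilde\beta$ on $M$ which equals $\beta$ near the support of $\tau_C$. Take $\omega^s=\omega+s\tilde\beta$ for small $s$, and extend $\phi^s$ by the identity.
\end{proof}

\subsection
Let $p\in C$, and let $\Lambda,\Lambda'\subset T_pM$ be Lagrangian planes transverse to $T_pC$. Then $\Lambda'$ is the graph of a linear map $B:\Lambda\to T_pC$. We write
\[
 \Lambda<\Lambda'\quad\text{if}\quad \omega(Bx,x)>0\text{ for all nonzero }x\in\Lambda.
\]
This relation is respected by symplectic automorphisms preserving $C$. Identify $(T_pM,T_pC)$ symplectically with $(\C^2,\R^2)$. Then $\Lambda=(Q+i)\R^2$ and $\Lambda'=(Q'+i)\R^2$ for real symmetric matrices $Q,Q'$, and the relation says that $Q'-Q$ is positive definite. In particular it makes $\Lambda$ and $\Lambda'$ transverse.

\begin{lemma}\label{th:fibres}
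Let $L,L'$ be disjoint Lagrangian spheres, each meeting $C$ transversally in a single point, and let $L\cap C=\{p\}$. There is a Dehn twist $\tau$ along $C$ such that
\[
 \tau(L')\cap C=\tau(L')\cap L=\{p\},\qquad T_pL<T_p\,\tau(L').
\]
\end{lemma}

\begin{proof}
Identify $C$ with $S^2$ so that $L'\cap C=\{-p\}$. We may choose the Weinstein neighbourhood so that $L$ and $L'$ intersect it in the fibres over $p$ and $-p$. Indeed, in canonical coordinates $(q,\eta)$ centred at either point, the sphere is locally a graph $q=\nabla g(\eta)$, where $g$ and $\nabla g$ vanish at $0$. The flow of a cutoff of $-g(\eta)$ fixes $C$ and straightens this graph, and we then shrink the neighbourhood.

For $u\neq 0$, the base point of $\tau(u,-p)$ is at distance $\theta(|u|)<\pi$ from $-p$, so it is not $p$. Since $\tau(0,-p)=(0,p)$, and $\tau$ is the identity outside the neighbourhood, the intersections are as stated. Finally,
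\[
 \tau(u,-p)=(-u,\,p+u)+O(|u|^2).
\]
So $T_p\,\tau(L')$ is the graph of $B(\xi,0)=(0,-\xi)$ over $T_pL$, and $\omega(Bx,x)=|\xi|^2$ for $x=(\xi,0)$.
\end{proof}

\section{Fans and $D_4$-configurations}

\subsection
Iterating Lemma \ref{th:fibres} leads to the following kind of arrangement.

\begin{defn}
Let $k\geq 2$ be even. Lagrangian spheres $K_0,\dots,K_k$ form a \emph{fan} on $C$ if there is a point $p$ such that every $K_j$ meets $C$ transversally and only at $p$, and
\[
 K_{j-1}\cap K_j=\{p\},\qquad T_pK_{j-1}<T_pK_j\qquad(1\leq j\leq k).
\]
\end{defn}

\begin{prop}\label{th:fan}
If $K_0,\dots,K_k$ form a fan in a closed symplectic four-manifold, then $\phi(K_0)\cap K_k\neq\emptyset$ for every Hamiltonian diffeomorphism $\phi$.
\end{prop}

This is proved in Section \ref{sec:polygons}. A reader who wants only the nontriviality of $\tau_C^2$ can set $k=2$ throughout.

\begin{proof}[Proof of Theorem \ref{th:d4}]
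Suppose that $[\tau_C]^k=1$, where we may assume that $k\geq 2$ is even. In the sequence
\[
 (A_0,A_1,\dots,A_k)=(L_1,\;L_2,L_3,\;\dots,\;L_2,L_3),
\]
consecutive terms are disjoint. Let $\tau_j$ be the twist which Lemma \ref{th:fibres} gives for $(L,L')=(A_{j-1},A_j)$. Put $\psi_0=\mathrm{id}$, $\psi_j=\tau_1\cdots\tau_j$ and $K_j=\psi_j(A_j)$. Then
\[
 (C,K_{j-1},K_j)=\psi_{j-1}\big(C,A_{j-1},\tau_j(A_j)\big).
\]
By the lemma, any two of these three spheres meet exactly in one common point, at which $TK_{j-1}<TK_j$. That point is both $K_{j-1}\cap C$ and $K_j\cap C$, hence does not depend on $j$. So the $K_j$ form a fan.

Now $\psi_k$ is symplectically isotopic to the identity, so $K_k=\psi_k(L_3)$ is Lagrangian isotopic to $L_3$. Because $H^1(S^2;\R)=0$, there is a Hamiltonian diffeomorphism $\phi$ with $\phi(L_3)=K_k$. Then
\[
 \phi(K_0)\cap K_k=\phi(L_1\cap L_3)=\emptyset,
\]
contradicting Proposition \ref{th:fan}.
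\end{proof}

\begin{remark}
With only $L_1$ and $L_2$ available, an even number of steps leads back to $L_1$, and there is no contradiction. This is as it should be: the monotone $\CP{2}\#4\overline{\CP{2}}$ contains a chain of four Lagrangian spheres whose squared twists are all trivial \cite[Example 1.10]{lectures}.
\end{remark}

\subsection
To find $D_4$-configurations we use a real deformation of the $D_4$ singularity, in the manner of A'Campo \cite{acampo}:
\[
 f(x,y,z)=xy(1-x-y)-z^2.
\]
It has four critical points, all nondegenerate and in the plane $z=0$. Three are the vertices of the open real triangle $\Delta=\{x,y>0,\ x+y<1\}$, where $f=0$. The fourth is its centre, where $f=1/27$.

\begin{lemma}\label{th:affine}
Give $\C^3$ any K\"ahler form whose sign is reversed by complex conjugation $\kappa$. For small $c>0$, the surface $f^{-1}(c)$ contains a $D_4$-configuration.
\end{lemma}

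\begin{proof}
Let $C$ be the set of real points of $f^{-1}(c)$ lying over $\Delta$. On $\Delta\times\R$, the set $\{f\geq c\}$ is compact, and its only critical point is a nondegenerate maximum. Hence $C$ is a sphere. It is Lagrangian because $\kappa$ fixes it pointwise.

At a vertex, take the local unstable manifold $W$ of the gradient of $\mathrm{Re}\,f$. It has dimension three. The gradient is, up to sign, the Hamiltonian vector field of $\mathrm{Im}\,f$, so $W$ is isotropic and $f|W$ is real. Moreover, $f|W$ has a nondegenerate minimum at the vertex. So for small $c$ we get a small Lagrangian sphere $L=W\cap f^{-1}(c)$. The three vertices give three disjoint spheres.

The involution $\kappa$ preserves the metric and $\mathrm{Re}\,f$, hence also $L$. The real points of $W$ form the local unstable manifold of $f|\R^3$. At the origin, say, the quadratic part of $f$ is $xy-z^2$, so this is an arc whose tangent line lies in the cone $xy>z^2$. One half of the arc lies over $\Delta$, and the other over the opposite quadrant. Thus $L$ has exactly two real points, and exactly one of them is on $C$. Since this is an isolated fixed point of the involution $\kappa|L$, the derivative of $\kappa$ there is $-1$ on $TL$. It is $+1$ on $TC$, so the intersection is transverse. The other vertices are treated in the same way.
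\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main} and Corollary \ref{th:fragile}]
By Theorem \ref{th:d4} and Proposition \ref{th:potential}, it suffices to find a $D_4$-configuration in $M$. Let $F=(F_1,\dots,F_n)$ be the equations of $M$, of degrees $d_1\geq\dots\geq d_n$. By hypothesis, either $d_1\geq 3$ or $d_1=d_2=2$. In affine coordinates $(x,y,z,w_2,\dots,w_n)$, put
\[
 G=\begin{cases}
 (f-c,\ w_2,\ \dots,\ w_n) & \text{if } d_1\geq 3,\\
 (w_2(1-x-y)-z^2-c,\ w_2-xy,\ w_3,\ \dots,\ w_n) & \text{otherwise.}
 \end{cases}
\]
In both cases, $G$ cuts out transversally a copy of $f^{-1}(c)\subset\C^3$, where $\C^3$ is embedded in $\C^{n+2}$ as the graph of a real polynomial map independent of $c$. Lemma \ref{th:affine} applies to the restriction of the Fubini-Study form, and gives a $D_4$-configuration in $\{G=0\}$.

Homogenize $G_i$ to degree $d_i$, and let $M_\lambda\subset\CP{n+2}$ be the zero set of $(1-\lambda)G+\lambda F$. The set of $\lambda\in\C$ for which $M_\lambda$ is not cut out transversally is Zariski closed and omits $1$, hence is finite. Choose a smooth path $\lambda(t)$ from $0$ to $1$ which avoids it for $t>0$. Consider the manifold of pairs $(t,x)$ such that $x$ is a transversally cut out point of $M_{\lambda(t)}$. The pullback of the Fubini-Study form to this manifold is closed, and nondegenerate on the fibres of $t$. Its kernel contains a unique lift of $\partial_t$, whose flow is symplectic between fibres. Near our compact configuration this flow exists for a short time. It then continues until $t=1$, because the projection is proper over $(0,1]$. This carries the configuration into $M_1=M$.
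\end{proof}

\section{Pseudo-holomorphic polygons}\label{sec:polygons}

\subsection
It remains to prove Proposition \ref{th:fan}. Put $K_{k+1}=C$ and read indices modulo $k+2$. Then consecutive spheres meet transversally, and only at $p$.

We use the standard analysis of the Cauchy-Riemann equation, with a compactly supported Hamiltonian term, on a disc with boundary punctures and Lagrangian boundary conditions which are transverse at the punctures \cite{floer,oh-book,book}. A finite energy solution $u$ converges exponentially at each puncture to an intersection point, here necessarily $p$, and its linearized operator $D_u$ is Fredholm. A sequence of bounded energy has a subsequence converging to a solution with holomorphic spheres, discs and strips attached. Area and index are additive in this limit, where a sphere contributes $2c_1$ and a disc its Maslov index $\mu$. If nothing nonconstant splits off, the subsequence converges in the moduli space itself.

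We also need Lazzarini's theorem \cite{lazzarini}: the class in $H_2(M,K)$ of a nonconstant $J$-holomorphic disc with boundary on a closed Lagrangian submanifold $K$ is a sum, with positive integer coefficients, of classes of simple $J$-holomorphic discs with boundary on $K$.

\begin{lemma}\label{th:generic}
For a generic path $(J_t)_{0\leq t\leq 1}$ of compatible almost complex structures, the following nonconstant curves all contribute at least $2$ to the index:
\begin{enumerate}
\item $J_t$-holomorphic spheres, for any $t$;
\item $J_0$- or $J_1$-holomorphic discs with boundary on some $K_j$;
\item finite energy strips $w:\R\times[0,1]\to M$ solving $\partial_sw+J_t(w)\partial_tw=0$, with $w(s,0)\in K_j$ and $w(s,1)\in K_{j\pm1}$, for $j$ even.
\end{enumerate}
\end{lemma}

\begin{proof}
Generically, simple spheres (with $t$ as a parameter), simple discs, and strips form smooth moduli spaces of the expected dimension \cite{ms,fhs,oh-discs}. Modulo reparametrization these dimensions are $2c_1-1$, $\mu-1$ and $\ind D_w-1$ respectively, so $2c_1$, $\mu$ and $\ind D_w$ are positive. They are also even. For discs, this is because $K_j$ is orientable. A strip runs from $p$ to $p$, so its index is the difference of the Maslov indices of two loops of oriented Lagrangian planes. Finally, any nonconstant sphere covers a simple one, and Lazzarini's theorem takes care of non-simple discs.
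\end{proof}

\subsection
Fix such a path. Suppose, for a contradiction, that the time one map $\phi$ of a Hamiltonian $H(t,x)$ satisfies $\phi(K_0)\cap K_k=\emptyset$.

For $R\geq 1$, let $S_R$ be the rectangle $[-R-1,R+1]\times[0,1]$, with its four corners and $k-2$ fixed points of its right side removed. Number the boundary components $0,\dots,k+1$ anticlockwise, starting at the bottom. So the top has number $k$, and the left side has number $k+1$. For $k=2$ the boundary conditions will be as follows:
\begin{center}
\setlength{\unitlength}{1mm}
\begin{picture}(90,24)
\put(10,5){\framebox(70,14){Hamiltonian term}}
\put(22,5){\line(0,1){14}}
\put(68,5){\line(0,1){14}}
\put(43,1){$K_0$}
\put(82,11){$K_1$}
\put(43,21){$K_2$}
\put(5,11){$C$}
\end{picture}
\end{center}
Near each puncture, a rescaled logarithm identifies $S_R$ holomorphically with a half-strip $\R^\pm\times[0,1]$, with the even-numbered side on $\R^\pm\times\{0\}$. Choose a smooth function $\chi:S_R\to[0,1]$ which is $0$ on the even sides, $1$ on the odd sides, and equal to the second strip coordinate near each puncture. We take it to vanish near $[-R,R]\times[0,1]$, and to be independent of $R$, up to translation, on the two remaining squares.

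Choose cutoff functions $\rho_R:\R\to[0,1]$, depending smoothly on $R$ and supported in $[-R,R]$, such that $\rho_1=0$, $\int|\rho_R'|\leq 2$, and $\rho_R=1$ on $[-R+1,R-1]$ when $R\geq 2$. Put
\[
 H_R(s,t,x)=\rho_R(s)H(t,x)+P(R,s,t,x).
\]
Here $P$ is a smooth perturbation with $|\partial_sP|\leq 1$. It vanishes for $R=1$, and for $(s,t)$ outside the disc $D$ of radius $1/4$ about $(0,1/2)$. Consider maps $u:S_R\to M$ satisfying
\begin{equation}\label{eq:polygon}
\begin{cases}
 \partial_su+J_{\chi(s,t)}(u)\big(\partial_tu-X_{H_R}(s,t,u)\big)=0,\\
 u \text{ maps the $j$-th boundary component to }K_j,\\
 E(u)=\int_{S_R}|\partial_su|^2\,ds\,dt<\infty.
\end{cases}
\end{equation}
Let $\MM$ be the space of pairs $(R,u)$, where $R\geq 1$ and $u$ is a solution with $\int u^*\omega=0$ and $\ind D_u=0$. Both conditions depend only on the homotopy class of $u$. The equation gives $|\partial_su|^2=\omega(\partial_su,\partial_tu)-dH_R(\partial_su)$. Integrating by parts in $s$, we get for $(R,u)\in\MM$
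\begin{equation}\label{eq:energy}
 E(u)=\int_{S_R}(\partial_sH_R)(s,t,u)\,ds\,dt\leq 2\max|H|+1.
\end{equation}

\begin{lemma}\label{th:start}
The only point of $\MM$ with $R=1$ is the constant map $u=p$, and its operator $D_u$ is invertible.
\end{lemma}

\begin{proof}
Since $H_1=0$, \eqref{eq:energy} gives $E(u)=0$, so $u$ is constant and equal to $p$. For this map, $D_u\xi=\partial_s\xi+J_\chi(p)\partial_t\xi$, where $\xi:S_1\to T_pM$ has boundary values in the planes $T_pK_j$. If $D_u\xi=0$, then $\int|\partial_s\xi|^2=\int\xi^*\omega_p=0$ by Stokes' theorem, so $\xi=0$. It remains to check that the index is zero.

Identify $(T_pM,T_pC)$ with $(\C^2,\R^2)$, and write $T_pK_j=(Q_j+i)\R^2$ for $0\leq j\leq k$. Then $Q_0<\dots<Q_k$. Deform $J_\chi(p)$ to $i$, and deform each $Q_j$ linearly to $j\cdot\mathrm{Id}$. Consecutive planes stay transverse, so the index does not change. The operator is now the sum of two copies of $\bar\partial$ on $\C$-valued functions, with the boundary conditions
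\[
 \R,\quad i\R,\quad (1+i)\R,\quad\dots,\quad (k+i)\R
\]
in anticlockwise order around $S_1$. By the Riemann-Roch formula \cite[Section 11]{book}, each copy has index $1+m$, where $m$ is the Maslov index of the loop obtained by turning each line clockwise until it first reaches the next one. Our lines make a single clockwise half-turn, so $m=-1$.
\end{proof}

\begin{lemma}\label{th:end}
$R$ is bounded on $\MM$.
\end{lemma}

\begin{proof}
Let $\phi^t$ be the flow of $H$. If $\gamma:[0,1]\to M$ is a path from $K_0$ to $K_k$, then $t\mapsto(\phi^t)^{-1}\gamma(t)$ joins the disjoint compact sets $K_0$ and $\phi^{-1}(K_k)$. Hence there is a $\delta>0$ with $\int_0^1|\gamma'-X_H(t,\gamma)|^2dt\geq\delta$ for all such paths. Applying this to $\gamma=u(s,\cdot)$ for $1/2\leq|s|\leq R-1$ gives $E(u)\geq(2R-3)\delta$ when $R\geq 2$. Now compare with \eqref{eq:energy}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{th:fan}]
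For $R>1$, varying $P$ changes $X_{H_R}$ by an arbitrary vector at any given interior point of $D$. An element of the cokernel of $D_u$ which annihilates all such variations vanishes on $D$, hence everywhere by unique continuation. By the Sard-Smale theorem we can therefore choose $P$ so that all solutions of \eqref{eq:polygon} with $R>1$ are regular, with $R$ counted as a variable. In particular, all of them have $\ind D_u\geq -1$. Together with Lemma \ref{th:start}, this shows that $\MM$ is a one-manifold with exactly one boundary point.

Take a sequence in $\MM$. By \eqref{eq:energy} and Lemma \ref{th:end}, a subsequence converges to a solution $(R,u)$ with $N\geq 0$ nonconstant spheres, discs and strips attached. These are of the kinds listed in Lemma \ref{th:generic}, by the choice of $\chi$. If $R=1$, all components are holomorphic and their areas add up to zero, so $N=0$. If $R>1$, additivity of the index gives
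\[
 0\geq\ind D_u+2N\geq -1+2N,
\]
so again $N=0$. Thus $\MM$ is compact. A compact one-manifold has an even number of boundary points, and this contradiction completes the proof.
\end{proof}

\end{document}
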